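\documentclass[12pt,a4paper]{article}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\im}{\mathrm{Im\,}}
\newcommand{\re}{\mathrm{Re\,}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}

\title{Symplectic squeezing and non-squeezing\\ for nonlinear Dirac equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We exhibit a nonlinear Dirac equation on the circle whose time-one map sends a large ball of the symplectic phase space $L^2$ into a thin cylinder. The equation is local, autonomous, Lorentz invariant and charge preserving, and its flow is global and bi-Lipschitz on bounded sets. Hence Gromov's non-squeezing theorem can fail for a classical field theory. We also prove that, in the same class of equations, non-squeezing holds for all balls and all times as soon as the nonlinearity is even at large amplitudes. This covers the massive Thirring and Gross--Neveu models. The proof rests on a general principle, which reduces non-squeezing in Hilbert space to the existence of approximate fixed points.
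\end{abstract}

\section*{Introduction}

A complex Hilbert space $\HH$ carries the real inner product $\langle\cdot,\cdot\rangle:=\re\langle\cdot,\cdot\rangle_{\C}$ and the symplectic form $\omega_0:=\im\langle\cdot,\cdot\rangle_{\C}$. Given $w_*\in\HH$, a unit vector $\ell\in\HH$ and $\zeta\in\C$, consider the ball and the cylinder
\[
B_R(w_*):=\{w\in\HH \mid \|w-w_*\|<R\},\qquad
Z_r(\ell,\zeta):=\{w\in\HH \mid |\langle w,\ell\rangle_{\C}-\zeta|<r\}.
\]
We call a map of $\HH$ \emph{non-squeezing} if it sends no ball of radius $R$ into a cylinder of radius $r<R$. By Gromov's theorem \cite{gro85}, every symplectomorphism has this property when $\dim\HH<\infty$.

Kuksin \cite{kuk95} raised the question for flows of Hamiltonian PDEs, where non-squeezing means that the energy cannot leave a Fourier mode uniformly over a ball of initial data. He proved it for compact perturbations of linear flows. It has since been established for the cubic Schr\"odinger equation on the circle \cite{bou94} and on the plane \cite{kvz21}, for KdV \cite{ckstt05,nte22} and for BBM \cite{rou10}, among others. Abstract results under convexity or regularity assumptions are proved in \cite{am15,st16}, and further ones are listed in the introduction of \cite{abb26}. In the latter paper, Abbondandolo showed that a smooth symplectomorphism of $\ell^2$ can squeeze. His map is an infinite composition of cut-off rotations and is not uniformly continuous on the ball being squeezed. So it leaves open the question which motivated the subject: is the flow of a well-posed Hamiltonian PDE always non-squeezing?

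\medskip

In this paper we show that the answer is no, and we identify a symmetry which restores non-squeezing. Let $\T:=\R/\Z$ and $\HH:=L^2(\T,\C^N\times\C^N)$. We study the nonlinear Dirac equation
\begin{equation}
\label{e:dirac}
(\partial_t+\partial_x)u=i\nabla_uF(u,v),\qquad (\partial_t-\partial_x)v=i\nabla_vF(u,v)
\end{equation}
for $w=(u,v)$, where $F:\C^N\times\C^N\to\R$ and $\nabla$ is the real gradient. This is the Hamiltonian equation $\partial_tw=i\nabla H(w)$ on $(\HH,\omega_0)$ of
\[
H(u,v)=\int_{\T}\Bigl(\tfrac12\langle i\partial_xu,u\rangle-\tfrac12\langle i\partial_xv,v\rangle+F(u,v)\Bigr)dx .
\]
Set $\jb{u}:=(1+|u|^2)^{1/2}$. We say that the density $F$ is \emph{admissible} if it is smooth, satisfies $F(e^{i\theta}u,e^{i\theta}v)=F(u,v)$ for all $\theta\in\R$, and
\begin{equation}
\label{e:adm}
|\partial_u^j\partial_v^kF(u,v)|\leq C\jb{u}^{2-j}\jb{v}^{2-k}\qquad\mbox{for } j+k\leq2 .
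\end{equation}
The classical examples, with $N=1$, are the massive Thirring model and the massive Gross--Neveu (or Soler) model, given respectively by
\[
F=m\,\re(\bar uv)+|u|^2|v|^2\qquad\mbox{and}\qquad F=m\,\re(\bar uv)+\bigl(\re(\bar uv)\bigr)^2 .
\]
For admissible $F$, equation \eqref{e:dirac} has a global flow $\Phi^t$ on $\HH$, which preserves the norm (the charge) and is bi-Lipschitz on bounded sets, see Lemma \ref{l:gwp}. We call $F$ \emph{Lorentz invariant} if $F(\lambda u,\lambda^{-1}v)=F(u,v)$ for all $\lambda>0$. In this case \eqref{e:dirac}, seen on $\R^{1+1}$, is invariant under translations and boosts.

\begin{mainthm}
\label{t:A}
Let $0<r<R$ and $N=5$. There exist an admissible Lorentz invariant density $F$ and a smooth $w_*\in\HH$ with the following property. For every initial datum in $B_R(w_*)$, the first component $v_1$ of $v$ satisfies at time one
\[
\|v_1(1,\cdot)\|_{H^{-1}}:=\Bigl(\sum_{j\in\Z}\frac{|\hat v_1(1,j)|^2}{1+j^2}\Bigr)^{1/2}<r .
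\]
In particular, $\Phi^1$ maps $B_R(w_*)$ into a cylinder of radius $r$.
\end{mainthm}

Thus any prescribed number of Fourier modes of $v_1$ can be almost emptied, uniformly over an arbitrarily large ball. We say that $F$ is \emph{asymptotically even} if
\[
\lim_{|u|\to\infty}\sup_v\frac{|F(-u,v)-F(u,v)|}{\jb{u}^2\jb{v}^2}=0,\qquad
\lim_{|v|\to\infty}\sup_u\frac{|F(u,-v)-F(u,v)|}{\jb{u}^2\jb{v}^2}=0 .
\]
In physical terms, this is a discrete chiral symmetry, required only at large amplitudes. Every admissible polynomial has it, because its odd part in $u$ is linear in $u$, and likewise for $v$.

\begin{mainthm}
\label{t:B}
If $F$ is admissible and asymptotically even, then $\Phi^T$ is non-squeezing for every $T\in\R$. In particular, this holds for the massive Thirring and Gross--Neveu models.
\end{mainthm}

These models are $L^2$-critical, and Kuksin's compactness assumption fails in this class. For instance, $F=|u|^2|v|^2$ gives $\Phi^1(u,v)=(e^{2i\|v\|^2}u,e^{2i\|u\|^2}v)$, which is not weakly continuous.

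Let us state what we do not prove. The density in Theorem \ref{t:A} depends on $r$ and $R$. Its flow is smooth on $L^\infty$, but we do not claim that it is Fr\'echet differentiable on $L^2$, so the theorem does not decide the question from \cite{abb26} about maps with bounded derivatives of all orders. Our arguments use transport along characteristics and do not cover Schr\"odinger equations.

\medskip

Here are the ideas behind the proofs. Let a wave $c$ cross a medium $a$, to which it is coupled linearly with a strength depending on the position. If the coupling is very strong on a set $W$ and weak elsewhere, the medium absorbs the low frequencies of $c$ and emits essentially only the charge which it had in $W$. Hence we need a set $W$ on which $a$ has little charge. No fixed set will do for all $a$ in a ball, so we let the equation look for one. A first wave $d$ crosses the medium and records the integral $m$ of $1+|a|^2$ along its path. Whenever $m$ is close to a fixed lattice, it leaves a large mark in a further field $b$, and the mark then serves as coupling strength. However concentrated $a$ is, only a small fraction of its charge gets marked. As in \cite{abb26}, the control variables are partial charges, so that reading them only rotates phases. Cutting a function at the levels of its own primitive is a known way to build Lipschitz maps without approximate fixed points, see \cite{gk90}. Finally, we replace the coefficients which schedule these steps by additional fields of large amplitude, in the spirit of the extended phase space.

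For Theorem \ref{t:B} we do not apply Gromov's theorem to a truncated equation, since the initial datum it provides could be concentrated at the truncation scale. Abbondandolo and Majer \cite{am15} pointed out that the obstacle to a direct variational proof is the construction of Palais--Smale sequences. In Theorem \ref{t:brouwer} we show that all one needs is approximate fixed points for certain bounded Lipschitz maps built from the Hamiltonian. General Lipschitz maps need not have any \cite{goe73,ls85}. When $F$ is asymptotically even, however, changing the sign of a concentrated bump is almost a symmetry. As in Borsuk's theorem, the concentrated fixed points of a finite dimensional model then come in pairs. Since the total number is odd, some fixed point is not concentrated, and there the model is accurate.

\section{Setting and basic estimates}
\label{s:setting}

We write $\partial_\pm:=\partial_t\pm\partial_x$ and use the characteristic coordinates $\xi:=x-t$, $\eta:=x+t$, in which $\partial_+=2\partial_\eta$ and $\partial_-=-2\partial_\xi$. Norms without a subscript are $L^2$ norms. On $[0,T]\times\T$ we consider systems
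\begin{equation}
\label{e:sys}
\partial_+u=f(t,x,u,v),\qquad\partial_-v=g(t,x,u,v),
\end{equation}
where $u,v$ take values in Euclidean spaces and $f,g$ are smooth and satisfy
\begin{equation}
\label{e:null}
|\partial_uf|\leq C_0\jb{v}^2,\qquad|\partial_vf|+|\partial_ug|\leq C_0\jb{u}\jb{v},\qquad|\partial_vg|\leq C_0\jb{u}^2 .
\end{equation}
A \emph{field} is a bounded Borel map $w=(u,v)$ such that $u$ is uniformly Lipschitz along the lines $\xi=\mathrm{const}$ and $v$ along the lines $\eta=\mathrm{const}$. We set
\[
u^*(\xi):=\sup_t|u(t,\xi+t)|,\qquad v^*(\eta):=\sup_t|v(t,\eta-t)|,\qquad\|w\|_*:=\|u^*\|+\|v^*\| .
\]
The \emph{residuals} of $w$ are $r_1:=\partial_+u-f(t,x,w)$ and $r_2:=\partial_-v-g(t,x,w)$, and its \emph{defect} is
\[
\mathrm{def}(w):=\Bigl\|\int_0^T|r_1(t,\cdot+t)|\,dt\Bigr\|+\Bigl\|\int_0^T|r_2(t,\cdot-t)|\,dt\Bigr\| .
\]
A \emph{solution} is a field with vanishing residuals. By Picard iteration along characteristics, bounded Borel data have unique local solutions. These persist as long as they stay bounded, and depend smoothly on data and parameters in the sup norm. We often use that $\int_0^Th(x\pm2t)\,dt\leq(T+1)\int_\T h$ for $h\geq0$.

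The next two lemmata adapt known arguments for the Thirring and Gross--Neveu models \cite{del78,can11,huh13,zz15,sel17}.

\begin{lem}
\label{l:stab}
For every $\rho>0$ there is $C=C(C_0,T,\rho)$ with the following property. Let $w$ be a solution of \eqref{e:sys}, let $\tilde w$ be a field with $\|\tilde w\|_*\leq\rho$, and set $\Delta:=\|w(0)-\tilde w(0)\|+\mathrm{def}(\tilde w)$. If $\|w\|_*\leq\rho$ or $\Delta\leq1/C$, then
\[
\|w-\tilde w\|_*\leq C\Delta .
\]
\end{lem}

\begin{proof}
Assume first that $\|w\|_*\leq\rho$. Consider the function $E:=1+u^*+\tilde u^*+v^*+\tilde v^*$ on $\T$, and set $(y,z):=w-\tilde w$ and $\Theta:=E(\eta)|y|+E(\xi)|z|$. If $r_1,r_2$ are the residuals of $\tilde w$, then \eqref{e:null} gives
\begin{equation}
\label{e:diff}
|\partial_+y|\leq C_0E(\eta)\Theta+|r_1|,\qquad|\partial_-z|\leq C_0E(\xi)\Theta+|r_2| .
\end{equation}
The function $\mu(t,x):=\frac12\int_{x-t}^{x+t}E^2$ satisfies $0\leq\mu\leq C$, $\partial_+\mu=E(\eta)^2$ and $\partial_-\mu=E(\xi)^2$. With $\nu:=4C_0+2$ we obtain
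\[
\partial_+(e^{-\nu\mu}|y|^2)+\partial_-(e^{-\nu\mu}|z|^2)\leq e^{-\nu\mu}\bigl(-\Theta^2+2|r_1||y|+2|r_2||z|\bigr),
\]
and integration over $[0,T]\times\T$ yields $\|\Theta\|^2\leq C\Delta^2+C\Delta\|w-\tilde w\|_*$. Integrating \eqref{e:diff} along characteristics and using the Cauchy--Schwarz inequality, we also get $\|w-\tilde w\|_*\leq C\Delta+C\|\Theta\|$. These two bounds imply the claim.

In the second case, note that the norm $\|w-\tilde w\|_*$ taken over $[0,t]$ is continuous in $t$. As long as it is at most $1$, the first case applies with $\rho+1$ and bounds it by $C\Delta$. If $\Delta$ is small, it can therefore never reach $1$.
\end{proof}

\begin{lem}
\label{l:gwp}
Let $F$ be admissible. For bounded $w_0=(u_0,v_0)$, the solution of \eqref{e:dirac} is global and has constant norm. For $|t|\leq T$ and $\|w_0\|\leq\rho$ it satisfies
\begin{equation}
\label{e:env}
C^{-1}\jb{u_0(\xi)}\leq\jb{u}\leq C\jb{u_0(\xi)},\qquad C^{-1}\jb{v_0(\eta)}\leq\jb{v}\leq C\jb{v_0(\eta)},
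\end{equation}
where $C$ depends only on $T$, $\rho$ and the constant in \eqref{e:adm}. The solution maps extend uniquely to a flow $\Phi^t$ on $\HH$ which is bi-Lipschitz on bounded sets.
\end{lem}

\begin{proof}
The substitution $(t,x,F)\mapsto(-t,-x,-F)$ reduces us to $t\geq0$. Phase invariance gives $\partial_+|u|^2+\partial_-|v|^2=0$. So the norm is constant, and integration over a backward characteristic triangle yields
\[
2\int_0^t|v(s,x-t+s)|^2\,ds+2\int_0^t|u(s,x+t-s)|^2\,ds=\int_{x-t}^{x+t}|w_0|^2 .
\]
Since $|\partial_+\log\jb{u}|\leq C\jb{v}^2$ and $|\partial_-\log\jb{v}|\leq C\jb{u}^2$, this proves \eqref{e:env}, and hence global existence. The last statement follows from Lemma \ref{l:stab} by density.
\end{proof}

\section{The two building blocks}
\label{s:blocks}

In this section we squeeze by means of an equation with four components and coefficients depending on $(t,x)$. Set $J:=(0,\frac14)$ and $I:=(\frac12,\frac32)$, and identify $L^2(I)$ with $L^2(\T)$. Fix a smooth function $k:\R\to[0,1]$ which is positive exactly on $I$. The first building block is a linear absorber.

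\begin{lem}
\label{l:absorber}
There is a nonincreasing function $\varrho$, with $\varrho(D)\to0$ for $D\to\infty$, such that the following holds. Let $A:J\to\R$ be bounded and let $(a,c)$ be a bounded solution of
\begin{equation}
\label{e:abs}
\partial_\eta a=iA(\xi)k(\eta)c,\qquad-\partial_\xi c=iA(\xi)k(\eta)a,\qquad(\xi,\eta)\in J\times I .
\end{equation}
Set $a_{\rm in}:=a(\cdot,\frac12)$, $c_{\rm in}:=c(\frac14,\cdot)$ and $c_{\rm out}:=c(0,\cdot)$. Then for every measurable $W\subset J$,
\[
\|c_{\rm out}\|_{H^{-1}}\leq\varrho(\|A\|^2)\|c_{\rm in}\|+\|a_{\rm in}\|_{L^2(W)}+\|A\|_{L^2(J\setminus W)}\|a_{\rm in}\| .
\]
\end{lem}

\begin{proof}
Define the operator $(\mathcal{V}c)(\eta):=k(\eta)\int_{1/2}^\eta kc$ on $L^2(I)$. Eliminating $a$ gives $-\partial_\xi c=-A^2\mathcal{V}c+iAa_{\rm in}k$. Therefore, with $\tau(\xi):=\int_0^\xi A^2$,
\begin{equation}
\label{e:duhamel}
c_{\rm out}=e^{-\|A\|^2\mathcal{V}}c_{\rm in}+i\int_JA(\xi)a_{\rm in}(\xi)\,e^{-\tau(\xi)\mathcal{V}}k\,d\xi .
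\end{equation}
Let $\|\ell\|\leq1$ and $h(\tau):=\langle k,e^{-\tau\mathcal{V}^*}\ell\rangle_\C$. Since $\mathcal{V}+\mathcal{V}^*=\langle\cdot,k\rangle_\C\,k$, we have
\[
\frac{d}{d\tau}\|e^{-\tau\mathcal{V}^*}\ell\|^2=-|h(\tau)|^2 .
\]
So $e^{-\tau\mathcal{V}^*}$ is a contraction semigroup, $|h|\leq1$ and $\int_JA^2|h\circ\tau|^2\,d\xi\leq\int_0^\infty|h|^2\leq1$. Pair the integral in \eqref{e:duhamel} with $\ell$, and use the last bound on $W$ and the bound $|h|\leq1$ on $J\setminus W$. By the Cauchy--Schwarz inequality, the $L^2$ norm of this integral is at most $\|a_{\rm in}\|_{L^2(W)}+\|A\|_{L^2(J\setminus W)}\|a_{\rm in}\|$. The estimate follows with
\[
\varrho(D):=\sup\{\|e^{-D\mathcal{V}^*}\ell\|\mid\|\ell\|_{H^1(\T)}\leq1\}.
\]
As the unit ball of $H^1$ is compact in $L^2$, it remains to show that $e^{-D\mathcal{V}^*}\to0$ strongly. Writing $\ell/k$ as a function of $s=\int_\eta^{3/2}k^2$ is a unitary transformation, which turns $\mathcal{V}^*$ into the operator $\int_0^s$ on a bounded interval $(0,s_0)$. Multiplication by $e^{-s}$ conjugates the latter to the compression to $(0,s_0)$ of the convolution with $e^{-s}1_{\{s>0\}}$. This convolution is causal, so compressing it commutes with taking exponentials, and its Fourier multiplier is $(1+iy)^{-1}$. Since $|e^{-D/(1+iy)}|=e^{-D/(1+y^2)}$, we conclude by dominated convergence.
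\end{proof}

The second building block produces the coefficient $A$ out of $a$. Choose $\kappa,\tilde\kappa\in C_c^\infty(J,[0,1])$ such that $\kappa=1$ on the support of $\tilde\kappa$, and $\tilde\kappa=1$ on an interval $J'$ of length $\frac18$. The rectangles
\[
\mathcal{R}_1:=\{\xi\in J,\ \tfrac14<\eta<\tfrac12\},\qquad\mathcal{R}_2:=\{\xi\in J,\ \eta\in I\}
\]
project injectively onto disjoint subsets of $(0,1)\times\T$. So we can regard
\[
\kappa_1:=\kappa(\xi)\kappa(\eta-\tfrac14),\qquad\kappa_2:=\tilde\kappa(\xi)\tilde\kappa(\eta-\tfrac14),\qquad\kappa_3:=\kappa(\xi)k(\eta)
\]
as smooth compactly supported functions on $(0,1)\times\T$. Denote by $\mathrm{dist}(s)$ the distance of $s\in\R$ from $\frac18\Z$. Given $0<\varepsilon<\frac1{100}$, let $\chi:\R\to[0,1]$ be smooth and $\frac18$-periodic, with $\chi(s)=1$ for $\mathrm{dist}(s)\leq2\varepsilon$ and $\chi(s)=0$ for $\mathrm{dist}(s)\geq3\varepsilon$. For $u=(a,b)$ and $v=(c,d)$ in $\C^2$, we set
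\begin{equation}
\label{e:F0}
F_0:=-2K\kappa_1\,\im d\,\jb{a}^2-2\Lambda\kappa_2\,\chi\Bigl(\frac{\re d}{K}\Bigr)\im b\,\jb{u}+2\gamma\kappa_3\,\re b\;\re(\bar ca).
\end{equation}

\begin{prop}
\label{p:model}
Given $0<r<R$, there are positive numbers $\varepsilon,\gamma,\Lambda,K,C$ such that for every bounded $w_0$ with $\|w_0\|\leq R$, equation \eqref{e:dirac} with density $F_0$ has a solution on $[0,1]\times\T$, which satisfies
\begin{equation}
\label{e:model}
|u|\leq C\jb{u_0(\xi)},\qquad|v|\leq|v_0(\eta)|+C,\qquad\|c(1,\cdot)\|_{H^{-1}}\leq\frac r2 .
\end{equation}
\end{prop}

\begin{proof}
We choose $\varepsilon,\gamma,D,\Lambda,K$, in this order, so that
\[
80\varepsilon(1+R^2)\leq\frac{r^2}{36},\qquad2\gamma(1+R)R\leq\frac r6,\qquad\varrho(D)R\leq\frac r6,
\]
\[
\gamma\Bigl(\frac{\Lambda\sqrt{2\varepsilon}}{16}-R\Bigr)\geq\sqrt D,\qquad\frac{R^2}{K^2\varepsilon^2}\leq\min\Bigl\{\frac1{16},\frac1{2\Lambda}\Bigr\}.
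\]
Outside of the two rectangles, $u$ and $v$ are constant along their characteristics. As time increases, $\eta$ increases along those of $u$ and $\xi$ decreases along those of $v$.

\emph{The first rectangle.} The fields enter $\mathcal{R}_1$ with their initial values. There $F_0$ does not depend on $c$, and depends on $a$ only through $|a|$. Hence $c=c_0(\eta)$ and $|a|=|a_0(\xi)|$. The equation for $\re d$ reads $-\partial_\xi\re d=K\kappa_1\jb{a_0}^2$, so on the support of $\kappa_2$ we have
\begin{equation}
\label{e:pointer}
\frac{\re d}{K}=m(\xi)+\frac{\re d_0(\eta)}{K},\qquad m(\xi):=\int_\xi^{1/4}\kappa\jb{a_0}^2\in[0,1+R^2].
\end{equation}
For each $\xi$, the field $b$ then solves an ODE in $\eta$. Writing $\chi$ for $\chi(\re d/K)$, this ODE gives
\begin{equation}
\label{e:mark}
\partial_\eta\re b=\Lambda\kappa_2\chi\Bigl(\jb{u}+\frac{(\im b)^2}{\jb{u}}\Bigr)\geq\Lambda\kappa_2\chi\jb{a_0},\qquad\partial_\eta\jb{u}=\Lambda\kappa_2\chi\,\re b .
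\end{equation}
In particular $\jb{u}\leq e^\Lambda\jb{u_0}$. Finally, $\im d$ and the phase of $a$ are found by integration, and $|d-d_0|\leq C$ because $|\partial_\xi d|\leq C\jb{u}^2$.

Denote by $b_1(\xi)$ the value of $b$ at $\eta=\frac12$, and set
\[
W:=\{\xi\in\mathrm{supp}\,\tilde\kappa\mid\mathrm{dist}(m(\xi))\leq4\varepsilon\},\qquad W':=\{\xi\in J'\mid\mathrm{dist}(m(\xi))\leq\varepsilon\}.
\]
The function $m$ is monotone, $m'=-\jb{a_0}^2$ on the support of $\tilde\kappa$, and $m(J')$ is an interval of length at least $\frac18$. Using $m$ as integration variable, we find
\begin{equation}
\label{e:window}
\int_W\jb{a_0}^2\leq80\varepsilon(1+R^2),\qquad\int_{W'}\jb{a_0}^2\geq2\varepsilon .
\end{equation}
Call $\eta$ bad if $|d_0(\eta)|>K\varepsilon$. The bad set has measure at most $\min\{\frac1{16},\frac1{2\Lambda}\}$. If $\eta$ is not bad, then \eqref{e:pointer} shows that $\kappa_2\chi=0$ for $\xi\notin W$, while $\kappa_2\chi=\tilde\kappa(\eta-\frac14)$ for $\xi\in W'$. Hence \eqref{e:mark} implies
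\[
|b_1|\leq e^{1/2}\jb{u_0}\quad\mbox{on }J\setminus W,\qquad\re b_1\geq\re b_0+\frac\Lambda{16}\jb{a_0}\quad\mbox{on }W' .
\]
By \eqref{e:window} and the choice of $\Lambda$, the function $A:=\gamma\kappa\,\re b_1$ therefore satisfies
\begin{equation}
\label{e:A}
\|A\|_{L^2(J\setminus W)}\leq2\gamma(1+R),\qquad\|A\|^2\geq D .
\end{equation}

\emph{The second rectangle.} In $\mathcal{R}_2$ the fields $\re b$ and $d$ are constant along their characteristics, and $(a,c)$ solves \eqref{e:abs} with the above $A$. Almost every characteristic of $v$ crosses $\mathcal{R}_2$ exactly once, and $c$ changes nowhere else. Thus $c_{\rm in}=c_0$, $c_{\rm out}=c(1,\cdot)$ and $|a_{\rm in}|=|a_0|$. By \eqref{e:window} and \eqref{e:A}, each of the three terms in Lemma \ref{l:absorber} is at most $r/6$. This is the last bound in \eqref{e:model}.

From $\partial_\eta|a|^2=\partial_\xi|c|^2$ we get $\|c(\xi,\cdot)\|\leq R$ for every $\xi$. Consequently $|a|\leq|a_0|+R|A|\leq C\jb{u_0(\xi)}$. The inequalities $|\partial_\eta\im b|\leq\gamma|c||a|$ and $|\partial_\xi c|\leq|A||a|$ now give the first two bounds in \eqref{e:model}.
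\end{proof}

\section{Construction of the density $F$}
\label{s:construction}

We now deduce Theorem \ref{t:A} from Proposition \ref{p:model}, whose constants are fixed from here on. We first cut off large values of $v$. Let $\theta:\R\to[0,1]$ be smooth, with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[4,\infty)$, and set $F_M:=\theta(|v|^2/M^2)F_0$.

\begin{lem}
\label{l:cutoff}
If $M$ is large enough, then for all bounded $w_0$ with $\|w_0\|\leq R$ the solution of \eqref{e:dirac} with density $F_M$ exists on $[0,1]\times\T$ and satisfies $\|w\|_*\leq C$ and $\|c(1,\cdot)\|_{H^{-1}}\leq\frac23r$.
\end{lem}

\begin{proof}
Uniformly in $M\geq1$, and also with $F_0$ in place of $F_M$, we have
\[
|\partial_u^jF_M|\leq C\jb{u}^{2-j}\jb{v}\quad(j\leq2),\qquad|\partial_u^j\partial_v^kF_M|\leq C\jb{u}^{2-j}\quad(k\geq1,\ j+k\leq2).
\]
So \eqref{e:null} holds with $C_0$ independent of $M$. Solutions stay bounded, since $|\partial_+u|\leq CM\jb{u}$ and $|\partial_-v|\leq C\jb{u}^2$. Regard the solution from Proposition \ref{p:model} as a field for the equation with density $F_M$. By \eqref{e:model}, its residuals vanish unless $\eta$ belongs to $S:=\{|v_0|>M-C\}$, and they satisfy
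\[
|r_1|\leq C\jb{u_0(\xi)}\jb{v_0(\eta)},\qquad|r_2|\leq C\jb{u_0(\xi)}^2 .
\]
Its defect is therefore at most $C|S|^{1/2}=O(1/M)$, and Lemma \ref{l:stab} applies.
\end{proof}

Fix such an $M$. We add a right-moving component $p$ and three left-moving components $q=(q_0,q_1,q_2)$, and write $U:=(a,b,p)$ and $V:=(c,d,q)$. The map $(t,x)\mapsto(e^{it},e^{2\pi i(x+t)})$ embeds $[0,1]\times\T$ into $\C^2$, so there are $\hat\kappa_j\in C_c^\infty(\C^2,\R)$ with
\[
\hat\kappa_j(e^{it},e^{2\pi i(x+t)})=\kappa_j(t,x),\qquad j=1,2,3 .
\]
Let $\vartheta$ be a smooth function which is $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac12,\infty)$. For $z\in\C^2$, set
\[
\begin{split}
\Psi(z,U,v):=\vartheta(|U|^2)\,\theta\Bigl(\frac{|v|^2}{M^2}\Bigr)\Bigl(&-2K\hat\kappa_1(z)\,\im d\,(|p|^2+|a|^2)\\
&-2\Lambda\hat\kappa_2(z)\,\chi\Bigl(\frac{\re d}{K}\Bigr)\im b\,|U|+2\gamma\hat\kappa_3(z)\,\re b\;\re(\bar ca)\Bigr).
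\end{split}
\]
This function is smooth, has compact support in $(z,v)$, vanishes for $|U|\leq\frac12$, and is positively homogeneous of degree two in $U$ for $|U|\geq1$. Define
\[
G(U,V):=\Psi\Bigl(\Bigl(\frac{q_1}{q_0},\frac{q_2}{q_0}\Bigr),\ \bar q_0U,\ \frac v{q_0}\Bigr)\quad\mbox{if }q_0\neq0,\qquad G(U,V):=0\quad\mbox{if }q_0=0 .
\]
Then $G$ is smooth, because it vanishes for $|q_0||U|\leq\frac12$. On its support $|q_0|$ is comparable to $|V|$, so the chain rule gives
\begin{equation}
\label{e:G}
|\partial_U^j\partial_V^kG|\leq C|U|^{2-j}|V|^{2-k}\qquad\mbox{for }j+k\leq2 .
\end{equation}
For a large number $L\geq1$, our density is
\[
F(a,b,p,c,d,q):=G\Bigl(a,b,\frac pL,c,d,\frac qL\Bigr)+\frac{|p|^2|q_1|^2}{2L^2}.
\]
It is invariant under $(U,V)\mapsto(\bar\lambda^{-1}U,\lambda V)$ for every $\lambda\in\C\setminus\{0\}$. For $|\lambda|=1$ this is phase invariance, and for $\lambda>0$ it is Lorentz invariance. By \eqref{e:G}, $F$ is admissible. The center $w_*$ of the ball is given by
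\[
a=b=c=d=0,\qquad p=q_0=q_1=L,\qquad q_2=Le^{2\pi ix}.
\]

\begin{proof}[Proof of Theorem \ref{t:A}]
After renaming $p/L$ and $q/L$ as $p$ and $q$, equation \eqref{e:dirac} becomes
\begin{equation}
\label{e:scaled}
\begin{aligned}
\partial_+(a,b)&=i\nabla_{(a,b)}G,&\qquad\partial_+p&=i|q_1|^2p+iL^{-2}\nabla_pG,\\
\partial_-(c,d)&=i\nabla_{(c,d)}G,&\partial_-q&=i|p|^2(0,q_1,0)+iL^{-2}\nabla_qG .
\end{aligned}
\end{equation}
This system satisfies \eqref{e:null} with $C_0$ independent of $L$. Take a bounded datum in $B_R(w_*)$, and let $w$ be the corresponding solution of \eqref{e:scaled}, which exists by Lemma \ref{l:gwp}. Define a field $\tilde w$ as follows. Its components $(a,b,c,d)$ form the solution from Lemma \ref{l:cutoff} with the same initial values as in $w$, and its other components are
\[
p=q_1=e^{it},\qquad q_0=1,\qquad q_2=e^{2\pi i(x+t)} .
\]
For these values of $p$ and $q$, we have $G=F_M(t,x,\cdot)$ as functions of $(a,b,c,d)$. Hence the only residuals of $\tilde w$ come from the terms containing $L^{-2}$, and $\mathrm{def}(\tilde w)\leq CL^{-2}$ by \eqref{e:G}. Moreover, $\|\tilde w\|_*\leq C$ and $\|w(0)-\tilde w(0)\|\leq R/L$. These constants depend neither on $L$ nor on the datum. If $L$ is large, Lemma \ref{l:stab} shows that the component $c$ of $w$ satisfies $\|c(1,\cdot)\|_{H^{-1}}\leq\frac34r$. By density, this bound holds for all data in $B_R(w_*)$. To reach $N=5$, we add two right-moving components on which $F$ does not depend.
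\end{proof}

\section{From approximate fixed points to non-squeezing}
\label{s:brouwer}

The rest of the paper is devoted to Theorem \ref{t:B}. In this section, $\HH$ is an arbitrary complex Hilbert space. A function $h:\HH\to\R$ is \emph{regular} if it is bounded and has a bounded Lipschitz gradient. Its Hamiltonian vector field is $i\nabla h$. A family of regular functions has the \emph{Brouwer property} if, for all members $h_1,\dots,h_D$ (repetitions allowed) and every complex $D\times D$ matrix $(A_{jk})$,
\[
\inf_{w\in\HH^D}\ \max_j\Bigl\|w_j-\sum_kA_{jk}\nabla h_k(w_k)\Bigr\|=0 .
\]
In finite dimension every family has this property, so the next result contains Gromov's theorem for Hamiltonian diffeomorphisms. Its proof combines Chaperon's broken orbits \cite{cha84} with the displacement argument of Hofer \cite{hof90} and Viterbo \cite{vit92}. We replace the minimax values used there by a single boundary value problem for gradient descent.

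\begin{thm}
\label{t:brouwer}
Let $H_t$, $t\in[0,1]$, be regular functions with uniformly Lipschitz gradients, such that $t\mapsto(H_t,\nabla H_t)$ is continuous in the sup norm. Let $\varphi$ be the time-one map and let $\ell$ be a unit vector. Assume the Brouwer property for the family consisting of all $H_t$ and of all regular functions of the form $\phi(\|z\|^2)$ or $\psi(\langle z,\ell\rangle)$ with $\phi,\psi$ smooth. Then $\varphi(B_R(0))\not\subset Z_r(\ell,\zeta)$ whenever $0<r<R$ and $\zeta\in\C$.
\end{thm}

\begin{proof}
Suppose that $\varphi(B_R(0))\subset Z:=Z_r(\ell,\zeta)$, and fix $\pi r^2<\alpha<\beta<\pi R^2$. Let $\psi$ be a smooth nondecreasing function going from $0$ to $\alpha$, such that $\{\psi'>0\}$ is a bounded interval and $\psi'(s)\geq2\sqrt{r^2-s^2}$ for $|s|\leq r$. Let $\phi$ be a smooth nonincreasing function going from $\beta$ to $0$, such that $\phi'>-\pi$ and $\{\phi'<0\}=(\rho_0^2,\rho_1^2)$ with $0<\rho_0<\rho_1<R$. Set
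\[
P(z):=\psi(\langle z,\ell\rangle-\re\zeta),\qquad Q(z):=\phi(\|z\|^2)\geq\beta-\pi\|z\|^2 .
\]
The time-one map of $P$ is $z\mapsto z+i\psi'\ell$, and it displaces $Z$ from itself. That of $Q$ is $z\mapsto e^{2i\phi'}z$. For $(s_1,s_2,s_3)\in[0,1]^3$, let $K^{(s_1,s_2,s_3)}_t$ be equal to
\[
4s_1H_{4t},\qquad4s_2P,\qquad-4s_1H_{3-4t},\qquad4s_3Q
\]
on the four successive quarters of $[0,1]$. Let $K^s$, $s\in[0,5]$, be the piecewise affine path of time-dependent Hamiltonians whose values at $s=0,1,\dots,5$ are
\[
K^{(0,1,0)},\quad K^{(1,1,0)},\quad K^{(1,1,1)},\quad K^{(1,0,1)},\quad K^{(0,0,1)},\quad Q .
\]
Since $P\geq0$, this path is pointwise nonincreasing for $s\in[2,3]$. Put $\Sigma:=[0,2]\cup[3,5]$.

\emph{Step 1: almost closed orbits.} The action of an orbit $z:[0,1]\to\HH$ of $K^s$ is
\[
\mathbb{A}_s(z):=\int_0^1\Bigl(K_t^s(z)-\tfrac12\langle i(z-z(0)),\dot z\rangle\Bigr)dt .
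\]
Consider a sequence of such orbits, with parameters $s\in\Sigma$ and $z(1)-z(0)\to0$. We claim that the distance of their actions from $\{0,\alpha,\beta\}$ tends to zero. Write $y_j:=z(j/4)$, and note that all speeds are uniformly bounded.

Let $s\in[1,2]$. If $\|y_3\|\leq\rho_1$, then $\|y_4\|\leq\rho_1$, and far enough in the sequence this forces $\|y_0\|<R$. Both $y_1=\varphi(y_0)$ and $y_2=\varphi(y_3)$ would then lie in $Z$, which is impossible since $P$ displaces $Z$. So eventually $\|y_3\|>\rho_1$, and the last arc is constant and does not contribute to the action. The latter conclusion is obvious for $s\in[0,1]$. In both cases $y_3-y_0\to0$. By Gronwall's lemma, the third arc is then asymptotically $C^1$-close to the first one run backwards, so their contributions cancel in the limit. Furthermore $y_2-y_1\to0$, that is, $\psi'\to0$ on the second arc. So the length of this arc tends to zero, and the value of $P$ on it approaches $\{0,\alpha\}$.

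For $s\in[3,4]$ the first and third arcs cancel exactly. Thus for $s\in[3,5]$ we are left with a reparametrized orbit of $Q$ of total time one. Since $\min\phi'>-\pi$, it can close up asymptotically only if $\phi'\to0$ on it. Then its length tends to zero and the value of $Q$ approaches $\{0,\beta\}$. This proves the claim.

\emph{Step 2: discretization.} Let $m\geq3$ be odd. Every $w=(w_0,\dots,w_{m-1})\in\HH^m$ is the sequence of midpoints $w_k=\frac12(z_k+z_{k+1})$ of a unique closed polygon $z_0,\dots,z_m=z_0$. The operator $(\mathsf{L}w)_k:=i(z_{k+1}-z_k)$ is given by a Hermitian $m\times m$ matrix, with eigenvectors $(e^{2\pi i\nu k/m})_k$ and eigenvalues $-2\tan(\pi\nu/m)$, $|\nu|<m/2$. Split $\HH^m=E^+\oplus E^-$ according to positive and nonpositive eigenvalues, and define
\[
\mathcal{A}_s(w):=\tfrac12\langle\mathsf{L}w,w\rangle+\mathcal{K}_s(w),\qquad\mathcal{K}_s(w):=\frac1m\sum_kK^s_{k/m}(w_k).
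\]
Note that $\langle\mathsf{L}w,w\rangle=-\sum_k\langle i(z_k-z_0),z_{k+1}-z_k\rangle$. If $\|\nabla\mathcal{A}_s(w)\|\leq m^{-2}$, then
\[
z_{k+1}-z_k=\frac im\nabla K^s_{k/m}(z_k)+O(m^{-2}).
\]
This is Euler's scheme for a bounded Lipschitz vector field which is piecewise uniformly continuous in time. Hence the orbit $z$ of $K^s$ starting at $z_0$ satisfies $\max_k\|z(k/m)-z_k\|\to0$ and $\mathbb{A}_s(z)-\mathcal{A}_s(w)\to0$ for $m\to\infty$, uniformly in $s$ and in such $w$. Set $\gamma:=\frac12(\alpha+\beta)$ and $\varepsilon:=\frac14(\beta-\alpha)$. By Step 1, we can fix $m$ so large that
\begin{equation}
\label{e:gap}
s\in\Sigma,\quad|\mathcal{A}_s(w)-\gamma|\leq\varepsilon\qquad\Rightarrow\qquad\|\nabla\mathcal{A}_s(w)\|>m^{-2},
\end{equation}
and $\alpha(1+4/m)\leq\gamma$. The latter inequality, the lower bound on $Q$ and $\tan(\pi/m)\geq\pi/m$ give
\begin{equation}
\label{e:link}
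\mathcal{A}_0\leq\gamma\quad\mbox{on }E^-,\qquad\mathcal{A}_5\geq\beta\quad\mbox{on }E^+ .
\end{equation}

\emph{Step 3: gradient descent.} Fix $\tau>0$ such that $1/\tau$ exceeds $\|\mathsf{L}\|$ and the Lipschitz constants of all $\nabla\mathcal{A}_s$. Then fix $n$ so large that $\sup|\mathcal{A}_{s+1/n}-\mathcal{A}_s|\leq\min\{\varepsilon,\frac12\tau m^{-4}\}$ for all $s$. Consider the recursion
\begin{equation}
\label{e:descent}
w^{j+1}=w^j-\tau\nabla\mathcal{A}_{j/n}(w^j),\qquad0\leq j<5n ,
\end{equation}
for which $\mathcal{A}_{j/n}(w^{j+1})\leq\mathcal{A}_{j/n}(w^j)-\frac\tau2\|\nabla\mathcal{A}_{j/n}(w^j)\|^2$. The inequality $\mathcal{A}_{j/n}(w^j)\leq\gamma$ passes from $j$ to $j+1$. Indeed, for $2\leq j/n<3$ this follows from the monotonicity of $K^s$. If $\mathcal{A}_{j/n}(w^j)\leq\gamma-\varepsilon$, it follows from the choice of $n$. In the remaining case it follows from \eqref{e:gap} and the choice of $n$. By \eqref{e:link},
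\begin{equation}
\label{e:low}
w^0\in E^-\qquad\Rightarrow\qquad\mathcal{A}_5(w^{5n})\leq\gamma .
\end{equation}

\emph{Step 4: the boundary value problem.} The operator $1-\tau\mathsf{L}$ is invertible and preserves $E^\pm$. So for every $y=(y^j)_{0\leq j<5n}$ the linear problem
\[
w^{j+1}=(1-\tau\mathsf{L})w^j-\tau y^j,\qquad w^0\in E^-,\qquad w^{5n}\in E^+
\]
has a unique solution $w=Ay$, where $A$ is a complex matrix. Let $y(w):=(\nabla\mathcal{K}_{j/n}(w^j))_j$. Each $K_t^s$ is a real multiple of a function in our family. Hence, for every $\delta>0$, the Brouwer property provides $\tilde w\in\HH^{m(5n+1)}$ with $\|\tilde w-Ay(\tilde w)\|\leq\delta$. The sequence $Ay(\tilde w)$ is bounded independently of $\delta$, satisfies both boundary conditions, and solves \eqref{e:descent} up to errors $O(\delta)$. The exact solution of \eqref{e:descent} with the same starting point therefore ends within distance $O(\delta)$ of a fixed bounded subset of $E^+$. By \eqref{e:link} and \eqref{e:low} we get $\beta-O(\delta)\leq\gamma$, which is false for small $\delta$.
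\end{proof}

\section{A parity argument}
\label{s:parity}

Let $\HH$ be a space of $L^2$ functions on $\T$ with values in a finite dimensional Hermitian space. For a Borel set $S\subset\T$, let $\sigma_S$ be the operator which changes the sign of a function on $S$. Given $n$, we call the intervals $[\frac{j-1}n,\frac jn)$ \emph{cells}, and we denote by $\Pi_n$ the orthogonal projector onto the functions which are constant on each cell.

A map $f:\HH\to\HH$ is \emph{tame} if it is Lipschitz on bounded sets and, for all $\rho,\varepsilon>0$, there is $\delta>0$ such that the following holds whenever $\|w\|\leq\rho$:
\begin{enumerate}
\item[(T1)] if $|S|\leq\delta$, then $\|f(\sigma_Sw)-\sigma_Sf(w)\|\leq\varepsilon$;
\item[(T2)] if $n\geq1/\delta$, $w=\Pi_nw$, and $w$ has $L^2$ norm at most $\delta$ on each cell, then $\|f(w)-\Pi_nf(w)\|\leq\varepsilon$.
\end{enumerate}
Constant maps, multiplications by constant matrices, and sums and Cartesian products of tame maps are tame. Conditions (T1) and (T2) pass to limits which are uniform on bounded sets.

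\begin{lem}
\label{l:closure}
\begin{enumerate}[(a)]
\item Compositions of tame maps are tame.
\item If $h_1,\dots,h_k$ have tame gradients and $\Gamma:\R^k\to\R$ is smooth, then $\Gamma(h_1,\dots,h_k)$ has a tame gradient.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $f$ and $g$ be tame. Condition (T1) for $g\circ f$ is clear. For every cell $S$ we have
\[
2\|f(w)\|_{L^2(S)}=\|\sigma_Sf(w)-f(w)\|\leq\|\sigma_Sf(w)-f(\sigma_Sw)\|+C\|w\|_{L^2(S)} .
\]
So if $w$ is as in (T2) with $\delta$ small, then $\Pi_nf(w)$ is close to $f(w)$ and has small norm on each cell. Applying (T2) for $g$ at $\Pi_nf(w)$ gives (T2) for $g\circ f$.

(b) By (T1), the difference
\[
h_j(\sigma_Sw)-h_j(w)=\int_0^1\langle\sigma_S\nabla h_j(t\sigma_Sw)-\nabla h_j(tw),w\rangle\,dt
\]
tends to zero with $|S|$, uniformly on bounded sets. The same is then true for the scalar coefficients in $\sum_j\partial_j\Gamma(h_1,\dots,h_k)\nabla h_j$, which gives (T1). Bounded scalar coefficients do not affect (T2).
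\end{proof}

\begin{prop}
\label{p:parity}
If $f$ is tame and has bounded range, then $\inf_w\|w-f(w)\|=0$. Consequently, the family of all regular functions with tame gradient has the Brouwer property.
\end{prop}

\begin{proof}
The second statement follows from the first one applied to $\HH^D$. Let $\|f\|\leq\rho-1$ and $0<\varepsilon<\frac13$. Take $\delta$ as in the definition of tameness and $n\geq\max\{1/\delta,4\rho^2/\delta^3\}$. Split the range of $\Pi_n$ as $Y=Y_1\oplus\dots\oplus Y_n$ according to the cells, and let $B\subset Y$ be the closed ball of radius $\rho$ centered at $0$. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac\delta2]$ and to $1$ on $[\delta,\infty)$. For $y\in Y$ we write $\chi_j:=\chi(\|y_j\|)$, and we identify sets of indices with unions of cells.

Choose a smooth map $f_1:Y\to Y$ with $\|f_1-\Pi_nf\|\leq\varepsilon$ on $B$, and consider the convex combination
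\[
f_2(y):=\sum_{S\subset\{1,\dots,n\}}\ \prod_{j\in S}\frac{\chi_j}2\ \prod_{j\notin S}\Bigl(1-\frac{\chi_j}2\Bigr)\ \sigma_Sf_1(\sigma_Sy).
\]
For $y\in B$, at most $4\rho^2/\delta^2$ of the $\chi_j$ are nonzero, so only sets of measure at most $\delta$ contribute. By (T1), $\|f_2-\Pi_nf\|\leq2\varepsilon$ on $B$. Given vectors $\upsilon_j\in Y_j$ and real linear endomorphisms $M_j$ of $Y_j$, set
\[
f_3(y):=f_2(y)+\sum_j\bigl((1-\chi_j)\upsilon_j+\chi_jM_jy_j\bigr).
\]
If $\chi_j=1$, adding $j$ to a set $S$ or removing it does not change the weight of $S$ in $f_2$. Therefore,
\begin{equation}
\label{e:equiv}
\|y_j\|\geq\delta\qquad\Rightarrow\qquad f_3(\sigma_{\{j\}}y)=\sigma_{\{j\}}f_3(y).
\end{equation}
For each $y$, the affine map $(\upsilon_j,M_j)_j\mapsto f_3(y)$ is onto $Y$. By Sard's theorem, we can choose the parameters so that all fixed points of $f_3$ are nondegenerate and $\|f_3-f_2\|\leq\varepsilon$ on $B$. Then $f_3$ maps $B$ into its interior, so it has an odd number of fixed points in $B$.

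Consider the fixed points with $\max_j\|y_j\|\geq\delta$. By \eqref{e:equiv}, changing the sign of the first $y_j$ with $\|y_j\|\geq\delta$ is a free involution on this set, which hence has even cardinality. So there is a fixed point $y\in B$ with $\|y_j\|<\delta$ for all $j$. By (T2), it satisfies $\|y-f(y)\|\leq4\varepsilon$.
\end{proof}

\section{Non-squeezing for even densities}
\label{s:even}

Let $F$ be admissible and asymptotically even. By time reversal we may assume that $T>0$. We start by regularizing $F$. Let $\varsigma$ be a smooth radial probability density supported in the unit ball of $\C^N$, and for $0<\varepsilon\leq\frac14$ set
\[
F^\varepsilon(u,v):=\iint F\bigl(u+\varepsilon\jb{u}y,\,v+\varepsilon\jb{v}y'\bigr)\varsigma(y)\varsigma(y')\,dy\,dy' .
\]
These densities are admissible, uniformly in $\varepsilon$, and \eqref{e:adm} gives
\[
|\nabla_u(F^\varepsilon-F)|\leq C\varepsilon\jb{u}\jb{v}^2,\qquad|\nabla_v(F^\varepsilon-F)|\leq C\varepsilon\jb{u}^2\jb{v}.
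\]
By Lemmata \ref{l:stab} and \ref{l:gwp}, their time-$T$ maps converge to $\Phi^T$ uniformly on bounded sets. Non-squeezing passes to such limits, so we may replace $F$ by $F^\varepsilon$. For fixed $\varepsilon$, we can let all derivatives fall on the mollifier. Hence we may assume that \eqref{e:adm} holds for all $j$ and $k$, and that $F_{\rm odd}(u,v):=F(-u,v)-F(u,v)$ satisfies
\begin{equation}
\label{e:odd}
|\nabla_uF_{\rm odd}|\leq(\tau\jb{u}+C_\tau)\jb{v}^2,\qquad|\nabla_vF_{\rm odd}|\leq(\tau\jb{u}^2+C_\tau)\jb{v}\qquad\forall\tau>0,
\end{equation}
together with the analogous bounds with $u$ and $v$ interchanged.

For $\lambda\in[0,1]$, let $w^\lambda=(u,v)$ be the solution of \eqref{e:dirac} with density $\lambda F$ and datum $w_0$, and set
\[
\varphi_\lambda(w_0):=\bigl(u(T,\cdot+T),\,v(T,\cdot-T)\bigr).
\]
Then $\varphi_0=\mathrm{id}$, and $\Phi^T$ is $\varphi_1$ followed by a unitary map. In the next two proofs, $w_0$ is bounded with $\|w_0\|\leq\rho$, constants depend on $\rho$, $T$ and $F$, and $E:=\jb{u_0}+\jb{v_0}$. The conclusions extend to all data by density.

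\begin{lem}
\label{l:tame}
The maps $\varphi_\lambda$ and $\varphi_\lambda^{-1}$ are tame.
\end{lem}

\begin{proof}
We treat $\varphi_\lambda$, the proof for the inverse being the same with time reversed.

(T1). Change the sign of $u$ on all characteristics with $\xi\in S$. The residuals of the resulting field vanish for $\xi\notin S$, and have moduli $\lambda|\nabla_uF_{\rm odd}|$ and $\lambda|\nabla_vF_{\rm odd}|$ for $\xi\in S$. By \eqref{e:env} and \eqref{e:odd}, its defect is at most $C\tau+CC_\tau|S|^{1/2}$ for every $\tau>0$. By Lemma \ref{l:stab}, $\varphi_\lambda$ commutes with $(u_0,v_0)\mapsto(\sigma_Su_0,v_0)$ up to an error which tends to zero with $|S|$. The same holds for $v$, and (T1) follows.

(T2). Let $w_0$ be as in (T2), with $\delta\leq\min\{1,T\}$. Then $E$ is constant on cells, and the integral of $E^2$ over any interval of length $1/n$ is at most $C\delta$. We use characteristic coordinates, in which \eqref{e:env} gives
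\[
|\partial_\eta u|\leq CE(\xi)E(\eta)^2,\qquad|\partial_\xi v|\leq CE(\xi)^2E(\eta).
\]
Let $\xi<\xi'$ lie in the same cell. For $\eta\in[\xi',\xi+2T]$ we get $|v(\xi,\eta)-v(\xi',\eta)|\leq C\delta E(\eta)$. Hence $y(\eta):=u(\xi,\eta)-u(\xi',\eta)$ satisfies
\[
|y'(\eta)|\leq CE(\eta)^2\bigl(|y(\eta)|+\delta E(\xi)\bigr),\qquad|y(\xi')|\leq C\delta E(\xi),
\]
where the second bound uses $u_0(\xi)=u_0(\xi')$. Gronwall's lemma gives $|y(\xi+2T)|\leq C\delta E(\xi)$. On the remaining interval $[\xi+2T,\xi'+2T]$, the function $u(\xi',\cdot)$ changes by at most $C\delta E(\xi)$. So the first component of $\varphi_\lambda(w_0)$ oscillates by at most $C\delta E$ on each cell. The same is true for the second one, and $\|(1-\Pi_n)\varphi_\lambda(w_0)\|\leq C\delta$.
\end{proof}

\begin{lem}
\label{l:isotopy}
There are $C^1$ functions $H_\lambda:\HH\to\R$, with $H_\lambda(0)=0$ and tame gradients, such that $\partial_\lambda\varphi_\lambda=i\nabla H_\lambda\circ\varphi_\lambda$. The map $(\lambda,w)\mapsto\nabla H_\lambda(w)$ is Lipschitz on bounded sets.
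\end{lem}

\begin{proof}
Write $f:=i\nabla_uF$ and $g:=i\nabla_vF$. The derivative $\dot w=(\dot u,\dot v):=\partial_\lambda w^\lambda$ vanishes at $t=0$ and solves
\begin{equation}
\label{e:lin}
\partial_+\dot u=\lambda\,df(w^\lambda)\dot w+f(w^\lambda),\qquad\partial_-\dot v=\lambda\,dg(w^\lambda)\dot w+g(w^\lambda).
\end{equation}
By \eqref{e:env}, the functions $y:=|\dot u|/\jb{u_0(\xi)}$ and $z:=|\dot v|/\jb{v_0(\eta)}$ satisfy
\[
\partial_+y\leq CE(\eta)^2(1+y+z),\qquad\partial_-z\leq CE(\xi)^2(1+y+z).
\]
Let $\mu:=\frac12\int_{x-t}^{x+t}E^2$, and let $\Upsilon$ be the supremum of $e^{-4C\mu}\max\{y,z\}$, which is finite. Integration along characteristics gives $\Upsilon\leq\frac14(1+2\Upsilon)$, so $\Upsilon\leq\frac12$. Using \eqref{e:env} again, we obtain $|\dot u|\leq C_1\jb{u}$ and $|\dot v|\leq C_1\jb{v}$ with $C_1=C_1(\rho,T,F)$.

We may therefore multiply the right-hand sides of \eqref{e:lin} by
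\[
\theta\Bigl(\frac{|\dot u|^2}{C_1^2\jb{u}^2}\Bigr)\,\theta\Bigl(\frac{|\dot v|^2}{C_1^2\jb{v}^2}\Bigr),
\]
with $\theta$ as in Section \ref{s:construction}, without affecting our solutions. Since \eqref{e:adm} holds up to order three, the resulting system for $(u,\dot u)$ and $(v,\dot v)$ satisfies \eqref{e:null}. Its solution for the parameter $\lambda'$ has defect $O(|\lambda-\lambda'|)$ for the parameter $\lambda$. By Lemma \ref{l:stab}, $\varphi_\lambda(w_0)$ and $\partial_\lambda\varphi_\lambda(w_0)$ are Lipschitz in $(\lambda,w_0)$ on bounded sets. So is $\varphi_\lambda^{-1}(w_0)$, by time reversal. In particular, the difference quotients of $\varphi_\lambda$ in $\lambda$ converge uniformly on bounded sets. By Lemmata \ref{l:tame} and \ref{l:closure} (a), the vector field $X_\lambda:=(\partial_\lambda\varphi_\lambda)\circ\varphi_\lambda^{-1}$ is tame. It is also Lipschitz in both variables on bounded sets.

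Let $w'$ be the derivative of $w^\lambda$ with respect to $w_0$ in a bounded direction. It solves the homogeneous version of \eqref{e:lin}, so the symmetry of the Hessian of $F$ yields
\[
\omega_0(\dot w(T),w'(T))=\int_0^T\!\!\int_\T dF(w^\lambda)w'\,dx\,dt .
\]
This says that, on $L^\infty$, the pull-back by $\varphi_\lambda$ of the one-form $\omega_0(X_\lambda,\cdot)=\langle-iX_\lambda,\cdot\rangle$ is the differential of $w_0\mapsto\iint F(w^\lambda)$. Hence this one-form is exact on $L^\infty$, with primitive $H_\lambda(w):=\int_0^1\langle-iX_\lambda(sw),w\rangle\,ds$. Since $X_\lambda$ is continuous on $\HH$ and $L^\infty$ is dense, $\nabla H_\lambda=-iX_\lambda$ on all of $\HH$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
Unitary maps send cylinders to cylinders of the same radius, so it suffices to show that $\varphi_1$ is non-squeezing. Given a ball $B_R(w_*)$, set $\rho:=\|w_*\|+R$ and
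\[
\widetilde H_\lambda(z):=\theta\bigl(\rho^{-2}\|w_*+z\|^2\bigr)H_\lambda(w_*+z).
\]
Since $\varphi_\lambda$ preserves the norm, the time-one map of $\widetilde H_\lambda$ agrees with $z\mapsto\varphi_1(w_*+z)-w_*$ on $B_R(0)$. By Lemma \ref{l:isotopy}, the functions $\widetilde H_\lambda$ meet the regularity assumptions of Theorem \ref{t:brouwer}. By Lemma \ref{l:closure}, they have tame gradients, and so do all functions $\phi(\|z\|^2)$ and $\psi(\langle z,\ell\rangle)$ with $\phi,\psi$ smooth. Proposition \ref{p:parity} provides the Brouwer property, and Theorem \ref{t:brouwer} shows that $\varphi_1(B_R(w_*))$ is contained in no cylinder of radius $r<R$.
\end{proof}

\begin{thebibliography}{CKSTT05}

\bibitem[Abb26]{abb26} A.~Abbondandolo, \emph{A symplectic Hilbert hotel}, arXiv:2611.29607.

\bibitem[AM15]{am15} A.~Abbondandolo and P.~Majer, \emph{A non-squeezing theorem for convex symplectic images of the Hilbert ball}, Calc. Var. Partial Differential Equations \textbf{54} (2015), 1469--1506.

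\bibitem[Bou94]{bou94} J.~Bourgain, \emph{Approximation of solutions of the cubic nonlinear Schr\"odinger equations by finite-dimensional equations and nonsqueezing properties}, Internat. Math. Res. Notices (1994), no.~2, 79--88.

\bibitem[Can11]{can11} T.~Candy, \emph{Global existence for an $L^2$ critical nonlinear Dirac equation in one dimension}, Adv. Differential Equations \textbf{16} (2011), 643--666.

\bibitem[Cha84]{cha84} M.~Chaperon, \emph{Une id\'ee du type ``g\'eod\'esiques bris\'ees'' pour les syst\`emes hamiltoniens}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{298} (1984), 293--296.

\bibitem[CKSTT05]{ckstt05} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao, \emph{Symplectic nonsqueezing of the Korteweg--de Vries flow}, Acta Math. \textbf{195} (2005), 197--252.

\bibitem[Del78]{del78} V.~Delgado, \emph{Global solutions of the Cauchy problem for the (classical) coupled Maxwell--Dirac and other nonlinear Dirac equations in one space dimension}, Proc. Amer. Math. Soc. \textbf{69} (1978), 289--296.

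\bibitem[Goe73]{goe73} K.~Goebel, \emph{On the minimal displacement of points under Lipschitzian mappings}, Pacific J. Math. \textbf{45} (1973), 151--163.

\bibitem[GK90]{gk90} K.~Goebel and W.~A. Kirk, \emph{Topics in metric fixed point theory}, Cambridge University Press, 1990.

\bibitem[Gro85]{gro85} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[Hof90]{hof90} H.~Hofer, \emph{On the topological properties of symplectic maps}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 25--38.

\bibitem[Huh13]{huh13} H.~Huh, \emph{Global solutions to Gross--Neveu equation}, Lett. Math. Phys. \textbf{103} (2013), 927--931.

\bibitem[KVZ21]{kvz21} R.~Killip, M.~Visan, and X.~Zhang, \emph{Finite-dimensional approximation and non-squeezing for the cubic nonlinear Schr\"odinger equation on $\R^2$}, Amer. J. Math. \textbf{143} (2021), 613--680.

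\bibitem[Kuk95]{kuk95} S.~B. Kuksin, \emph{Infinite-dimensional symplectic capacities and a squeezing theorem for Hamiltonian PDE's}, Comm. Math. Phys. \textbf{167} (1995), 531--552.

\bibitem[LS85]{ls85} P.~K. Lin and Y.~Sternfeld, \emph{Convex sets with the Lipschitz fixed point property are compact}, Proc. Amer. Math. Soc. \textbf{93} (1985), 633--639.

\bibitem[Nte22]{nte22} M.~Ntekoume, \emph{Symplectic nonsqueezing for the KdV flow on the line}, Pure Appl. Anal. \textbf{4} (2022), 401--448.

\bibitem[Rou10]{rou10} D.~Roum\'egoux, \emph{A symplectic non-squeezing theorem for BBM equation}, Dyn. Partial Differ. Equ. \textbf{7} (2010), 289--305.

\bibitem[Sel17]{sel17} S.~Selberg, \emph{Global existence in the critical space for the Thirring and Gross--Neveu models coupled with the electromagnetic field}, arXiv:1707.02719.

\bibitem[ST14]{st16} A.~Sukhov and A.~Tumanov, \emph{Symplectic non-squeezing in Hilbert space and discrete Schr\"odinger equations}, arXiv:1411.3989.

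\bibitem[Vit92]{vit92} C.~Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. \textbf{292} (1992), 685--710.

\bibitem[ZZ14]{zz15} Y.~Zhang and Q.~Zhao, \emph{Global solution to nonlinear Dirac equation for Gross--Neveu model in $1+1$ dimensions}, arXiv:1407.4221.

\end{thebibliography}

\end{document}
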